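\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{leftmargin=*,itemsep=4pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ddc}{i\partial\bar\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks[2]
\title[$C^2$ and $W^{2,p}$ estimates on Hermitian manifolds]
{Global $C^2$ and $W^{2,p}$ Estimates for Complex Hessian\\
Equations on Hermitian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an a priori $C^2$ estimate for a class of concave complex Hessian
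equations on compact Hermitian manifolds when the right-hand side is
positive and Dini continuous. The Dini condition is optimal. The class
contains the Monge--Amp\`ere equation, the $k$-Hessian equations and the
Monge--Amp\`ere equation for $(n-1)$-plurisubharmonic functions. For a
positive right-hand side which is only continuous, we obtain $C^{1,\beta}$
estimates for all $\beta<1$ and, for the $k$-Hessian equations, $W^{2,p}$
estimates for all finite $p$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a compact connected Hermitian manifold $(M,\chi)$ of complex dimension
$n\ge2$. Let $\Gamma\subsetneq\R^n$ be an open convex symmetric cone
containing the positive orthant. Let
$f\in C^\infty(\Gamma)\cap C(\overline\Gamma)$ be symmetric, concave,
homogeneous of degree one, positive in $\Gamma$ and zero on
$\partial\Gamma$. Our only further assumption on $f$ is that, for some
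$c_0>0$,
\begin{equation}\label{eq:structure}
 \frac{\partial f}{\partial\lambda_j}(\lambda)\ge
 c_0\frac{f(\lambda)}{|\lambda|},\qquad \lambda\in\Gamma,\quad 1\le j\le n.
\end{equation}
Let $\omega$ be a smooth real $(1,1)$-form, not necessarily closed, whose
eigenvalues $\lambda_\chi(\omega)$ lie in $\Gamma$, and write
$\omega_u=\omega+\ddc u$. Given a function $G$, we look for a function $u$
and a constant $b$ with
\begin{equation}\label{eq:main}
 f(\lambda_\chi(\omega_u))=e^{G+b},\qquad
 \lambda_\chi(\omega_u)\in\Gamma,\qquad \sup_Mu=0.
\end{equation}

By Lemma~\ref{lem:garding}, these assumptions hold for the $d$-th root of
any symmetric hyperbolic polynomial of degree $d$ whose G{\aa}rding cone
contains the positive orthant. The polynomial $\sigma_k$ gives the complex
$k$-Hessian equation, which for $k=n$ is the Monge--Amp\`ere equation. The
polynomials $\prod_{j_1<\dots<j_q}(\lambda_{j_1}+\dots+\lambda_{j_q})$ give
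the Monge--Amp\`ere equations for $q$-plurisubharmonic functions.

For smooth $G$ the problem is well understood. The Monge--Amp\`ere equation
was solved by Yau \cite{Yau} on K\"ahler manifolds and by Tosatti--Weinkove
\cite{TW1} on Hermitian manifolds; for $q=n-1$ see \cite{TW2}. The K\"ahler
$k$-Hessian equation was solved by Hou--Ma--Wu \cite{HMW} and
Dinew--Ko{\l}odziej \cite{DK}. The theory of Sz\'ekelyhidi \cite{Sz} covers
all the operators above. The second order estimates in these papers
differentiate $G$ twice.

For rough $G$ the model is the real Monge--Amp\`ere equation. Its strictly
convex solutions are $C^{2,\alpha}$ for positive H\"older densities and
$W^{2,p}$ for positive continuous densities, by Caffarelli \cite{Caf}, and
$C^2$ for positive Dini densities, see Wang \cite{XJW}. Lyu
\cite{Lyu1,Lyu2} has extended the $W^{2,p}$ and $C^{2,\alpha}$ theory to
real $k$-Hessian equations.

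On compact K\"ahler manifolds, Chen--Cheng \cite{CC} bounded the gradient of
solutions of the Monge--Amp\`ere equation under a square-Dini condition, and
asked whether $G\in C^\alpha$ implies a $C^{2,\alpha}$ estimate.
Li--Wang--Zheng \cite{LWZ} showed that it does. Xu \cite{Xu} proved the same
for the $k$-Hessian equation with $\chi$ K\"ahler and $\omega$ closed, and
Jin--Liu--Zhang \cite{JLZ} removed both of these assumptions. Huang--Zhang
\cite{HZ} treated the Dirichlet problem for the Monge--Amp\`ere equation.
These four papers assume H\"older continuity of $G$ and use an auxiliary
parabolic flow. Interior results need extra hypotheses. We mention the
$W^{2,p}$ estimate of Cheng--Xu \cite{ChX} for small perturbations, the
$C^2$ estimate of Hu--Sheng \cite{HS} for Dini densities under a quadratic
lower bound, and the regularity criteria in \cite{DHHLSZ,JLZ2}.

By a \emph{modulus} we mean a continuous concave nondecreasing function
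$\varpi$ on $[0,\infty)$ with $\varpi(0)=0$. We say that $G$ has modulus
$\varpi$ if $|G(x)-G(y)|\le\varpi(d_\chi(x,y))$. Every continuous function
on $M$ has a modulus. A modulus is \emph{Dini} if
$\int_0^1\varpi(s)\,ds/s<\infty$. Our first theorem extends the main results
of \cite{LWZ,Xu,JLZ} to Dini data and to all the operators above.

\begin{theorem}\label{thm:main}
Suppose that $G$ has a Dini modulus $\varpi$. Then \eqref{eq:main} has a
unique solution $(u,b)\in C^2(M)\times\R$, and
\[
 \|u\|_{C^2(M)}\le C(M,\chi,\omega,f,\varpi).
\]
The real Hessian of $u$ has a modulus of continuity depending only on the
same data. If $G\in C^\alpha(M)$ with $0<\alpha<1$, then
$\|u\|_{C^{2,\alpha}(M)}\le C(M,\chi,\omega,f,\alpha,\|G\|_{C^\alpha(M)})$.
\end{theorem}

Without the Dini condition we have the following.

\begin{theorem}\label{thm:cont}
Let $\varpi$ be any modulus, and let $u$ be a smooth solution of
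\eqref{eq:main}, where $G$ has modulus $\varpi$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item We have $\|u\|_{C^1(M)}\le C$ and, in the charts of a fixed finite
atlas,
\begin{equation}\label{eq:gradmod}
 |Du(y)-Du(y')|\le Cr\exp\Bigl(C\int_r^1\frac{\varpi(s)}s\,ds\Bigr),
 \qquad 0<r=|y-y'|\le1 .
\end{equation}
In particular $\|u\|_{C^{1,\beta}(M)}\le C_\beta$ for every $0<\beta<1$.
\item If $f=\sigma_k^{1/k}$, $1\le k\le n$, then
$\|u\|_{W^{2,p}(M)}\le C_p$ for every $p<\infty$.
\end{enumerate}
The constants depend only on $M,\chi,\omega,f,\varpi$ and the indicated
exponent. For $f=\sigma_k^{1/k}$ and every $G\in C(M)$, there are
$u\in\bigcap_{p<\infty}W^{2,p}(M)$ and $b\in\R$ satisfying \eqref{eq:main}
almost everywhere.
\end{theorem}

To our knowledge, the Dini estimate and Theorem~\ref{thm:cont} are new even
for the Monge--Amp\`ere equation on a K\"ahler manifold. Neither the Dini
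condition nor \eqref{eq:structure} can be dropped from
Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:sharp}
Let $M=\CC^n/(4\mathbb Z+4i\mathbb Z)^n$, and let $\omega=\chi$ be the
standard flat metric.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For every $f$ as above and every modulus $\varpi$ which is not Dini,
the smooth solutions of \eqref{eq:main} for which $G$ has modulus $\varpi$
are not bounded in $C^2(M)$.
\item Let $n=2$, $0<\alpha<1$, and $f=\sigma_2/\sigma_1$ on the positive
quadrant. There are smooth solutions $u_\epsilon$ of \eqref{eq:main}, with
$b=0$ and data $G_\epsilon$ bounded in $C^\alpha(M)$, such that
$\sup_M\tr_\chi\omega_{u_\epsilon}\to\infty$ as $\epsilon\to0$. Moreover,
there are $c>0$ and one smooth function $\underline u$ with
$\omega_{\underline u}\ge(e^{G_\epsilon}+c)\chi$ for all small $\epsilon$.
\end{enumerate}
\end{proposition}

The operator in (2) is that of the $J$-equation. It satisfies all our
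assumptions except \eqref{eq:structure}, and $\underline u$ is a
$\mathcal C$-subsolution, uniformly in $\epsilon$. Thus the Schauder
estimate is false in the full generality of \cite{Sz}.

The argument has three parts. It uses no flow and never differentiates $G$.

\begin{enumerate}
\item We maximize $\int u\,d\mu-u(y)-\rho(Q)$ over points $y$ and
probability measures $\mu$ near $y$. Here $Q$ is essentially a weighted
variance of $\mu$, and $\rho$ is concave. At a positive maximum we move the
atoms of $\mu$ by unitary maps. This shows that a multiple of $\omega_u(y)$
dominates an average of unitary conjugates of $\omega_u$ at the atoms. We
then dilate $\mu$ and change its weights. This shows that the gap has
relative size at least $-Q\rho''/\rho'$, up to a constant and a small error.
By \eqref{eq:structure} the gap is controlled \emph{linearly} by the
oscillation of $G$, which is why the Dini integral appears.

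\item A suitable $\rho$ admits no positive maximum. We obtain an upper bound
for second differences of $u$ which is quadratic in $\sup|du|$, as in
\cite{HMW}. The blow-up argument of \cite{DK,Sz} then bounds the gradient,
and \eqref{eq:gradmod} follows.

\item For the $k$-Hessian equation we compare $u$ with its semiconcave
envelopes. Integration by parts gives a good-$\lambda$ inequality for
$\tr_\chi\omega_u$, and hence the $W^{2,p}$ estimate.
\end{enumerate}

Maximum principles in several points go back to Korevaar \cite{Kor} and
Ishii--Lions \cite{IL}, and the use of convex envelopes in this context to
Alvarez--Lasry--Lions \cite{ALL}. The closest precedent we know for the first
part is the work of Hung--Liu--Trudinger \cite{HLT}, who use a three-point
function with variable weights to prove interior estimates under a Dini
condition. Solutions of the complex Monge--Amp\`ere equation are compared
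with their averages in \cite{HS,DHHLSZ}. Our weight and our unitary maps are
finite-difference counterparts of the test function and the third order
terms in \cite{HMW,Sz}. In the third part, the idea of integrating the strict
concavity of $\log\sigma_k$ to estimate a superlevel set of the trace is
taken from Xu \cite[Lemmas 6.1 and 6.2]{Xu}.

Section~\ref{sec:prelim} collects standard facts. The three parts occupy
Sections~\ref{sec:max}, \ref{sec:gradient} and \ref{sec:w2p}. The theorems
are proved in Section~\ref{sec:proof}, and Proposition~\ref{prop:sharp} in
Section~\ref{sec:examples}.

\medskip
\noindent\textbf{Declaration on the use of AI.}
The arguments and the text of this paper were produced by an AI model.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
On $\CC^n$ put $\langle w,z\rangle=\sum w^j\bar z^j$ and
$w\cdot z=\re\langle w,z\rangle$. We write $H[w]$ for the value of a
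quadratic form, and identify $i\sum H_{j\bar l}\,dz^j\wedge d\bar z^l$ with
the Hermitian form $H[w]=\sum H_{j\bar l}w^j\bar w^l$. If $D^2u$ is the real
Hessian, then
\begin{equation}\label{eq:levi}
 4\,\ddc u[w]=D^2u[w]+D^2u[iw].
\end{equation}
We set $\Delta_\chi=\chi^{j\bar l}\partial_j\partial_{\bar l}$.

Fix finitely many holomorphic charts with image $B_4\subset\CC^n$ such that
the balls $B_1$ cover $M$. In a chart, let $\Sigma(x)$ be the positive
definite matrix with $\chi_x[\Sigma(x)w]=|w|^2$, and let
$A_u(x)[w]=\omega_u(x)[\Sigma(x)w]$. The eigenvalues of $A_u$ are
$\lambda_\chi(\omega_u)$.

We also write $\Gamma$ for the set of Hermitian matrices with eigenvalues in
$\Gamma$. It is a convex cone, on which $f(\lambda(A))$ and
\[
 F(A)=\log f(\lambda(A))
\]
are smooth and concave, and $\tr A>0$; see \cite{CNS}. In particular every
solution satisfies $\Delta_\chi u\ge-C$.

\subsection{Properties of the operator}

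\begin{lemma}\label{lem:growth}
Let $A\in\Gamma$, $B\in\overline\Gamma$ and $P\ge0$, and let $|A|$ be the
Frobenius norm. Then
\[
 F(A+B+P)\ge F(A)+c_0\log\Bigl(1+\frac{\tr P}{|A|}\Bigr).
\]
\end{lemma}
\begin{proof}
A concave function which is homogeneous of degree one is superadditive, so
$F(A+B+P)\ge F(A+P)$. By \eqref{eq:structure},
$\frac d{ds}F(A+sP)\ge c_0\tr P/(|A|+s\tr P)$. Integrate over $0\le s\le1$.
\end{proof}

We recall some facts from G{\aa}rding \cite{Gar}. Let $\mathsf p$ be a real
homogeneous hyperbolic polynomial of degree $d$, positive on its G{\aa}rding
cone. This cone is open and convex, and $\mathsf p^{1/d}$ is concave on it
and zero on its boundary. For $A$ in the cone and any $B$, there are real
numbers $\gamma_1,\dots,\gamma_d$ with
\begin{equation}\label{eq:factor}
 \mathsf p(A+sB)=\mathsf p(A)\prod_{l=1}^d(1+s\gamma_l).
\end{equation}

\begin{lemma}\label{lem:garding}
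If $\mathsf p$ is a symmetric hyperbolic polynomial of degree $d\ge1$ on
$\R^n$ whose cone $\Gamma$ contains the positive orthant, then
$f=\mathsf p^{1/d}$ satisfies \eqref{eq:structure}.
\end{lemma}
\begin{proof}
Use \eqref{eq:factor} with $A=\lambda$ and $B=e_j$. Since
$\lambda+se_j\in\Gamma$ for $s\ge0$, all $\gamma_l$ are nonnegative. Since
$\sigma_1>0$ on $\Gamma$, the line meets $\partial\Gamma$ at some
$s\in[-\sigma_1(\lambda),0)$. Hence
$\partial_j\log\mathsf p=\sum\gamma_l\ge1/\sigma_1(\lambda)
\ge1/(\sqrt n|\lambda|)$.
\end{proof}

The next lemma is an integrated form of \cite[Lemma 6.1]{Xu}. It is used
only in Section~\ref{sec:w2p}.

\begin{lemma}\label{lem:strict}
Let $f=\sigma_k^{1/k}$ and $A,A'\in\Gamma$. Then
$DF(A)(A'-A)-F(A')+F(A)$ is nonnegative, and it is at least
$(\log2-\frac12)/k$ if $\tr A\ge2\tr A'$.
\end{lemma}
\begin{proof}
The polynomial $\sigma_k$ is hyperbolic on Hermitian matrices. Use
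\eqref{eq:factor} with $B=A'-A$. Then all $\gamma_l>-1$, and the expression
equals $k^{-1}\sum(\gamma_l-\log(1+\gamma_l))$, a sum of nonnegative terms.
If $\tr A\ge2\tr A'$, then $\tr(A+2B)\le0$. So the line meets
$\partial\Gamma$ at some $s\in(0,2]$, and some $\gamma_l\le-\frac12$.
\end{proof}

\subsection{The $C^0$ estimate and the Liouville theorem}
The following argument is that of B{\l}ocki \cite{Bl} and Sz\'ekelyhidi
\cite{Sz}. We repeat it to display the dependence on $G$.

\begin{lemma}\label{lem:c0}
If $G$ has modulus $\varpi$, every smooth solution of \eqref{eq:main}
satisfies $|G+b|\le C_0$ and $-C_0\le u\le0$, where
$C_0=C_0(M,\chi,\omega,f,\varpi)$.
\end{lemma}
\begin{proof}
We have $G+b\le F(A_0)$ at a maximum of $u$, and $G+b\ge F(A_0)$ at a
minimum. The oscillation of $G$ is at most $\varpi(\operatorname{diam}M)$,
so $G+b$ is bounded.

Since $\Delta_\chi u\ge-C$ and $\sup u=0$, the weak Harnack inequality
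\cite[Theorem 9.22]{GT} and a covering give $\int_M|u|^{p_0}\chi^n\le C$ for
some $p_0>0$. Let $x_0\in B_1$ be a minimum point of $u$, and put
$v=u+\epsilon|x-x_0|^2$ on $B_1(x_0)$. Here $\epsilon>0$ is fixed so that
the eigenvalues of $\omega-\epsilon\,\ddc|x|^2$ stay in a compact subset of
$\Gamma$. Let $E$ be the set where $v$ has a supporting affine function from
below with slope less than $\epsilon/2$. Then $Dv(E)\supset B_{\epsilon/2}$,
so $\int_E\det D^2v\ge c$. On $E$ we have $D^2v\ge0$, and
Lemma~\ref{lem:growth} bounds $\Delta_\chi v$. Hence $|E|\ge c$. Since
$u\le\inf u+\epsilon/2$ on $E$, the integral bound controls $\inf u$.
\end{proof}

\begin{theorem}[{Sz\'ekelyhidi \cite[Theorem 20]{Sz}}]\label{thm:liouville}
Let $v$ be a bounded Lipschitz function on $\CC^n$. Suppose that, for every
$C^2$ function $\varphi$, we have $\ddc\varphi\in\overline\Gamma$ at local
maxima of $v-\varphi$ and $\ddc\varphi\notin\Gamma$ at local minima. Then
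$v$ is constant.
\end{theorem}

In the a priori estimates we absorb $b$ into $G$. Thus a \emph{solution} is a
smooth function $u$ with $A_u\in\Gamma$, $F(A_u)=G$ and $\sup u=0$, where $G$
has modulus $\varpi$. The \emph{data} are $M,\chi,\omega,f,\varpi$, and
$C,c$ denote positive constants depending only on the data.

\section{A maximum principle for probability measures}\label{sec:max}

\subsection{The test function}
Let $u$ be a solution. For a parameter $0<\tau\le1$ put
\[
 K=1+\sup_M|du|_\chi,\qquad a=\tau/K .
\]
Choose $r_1>0$ so that, in each chart, the closed $\chi$-balls of radius
$r_1$ centered in $\overline B_2$ lie in $B_3$. Let $\mathcal X_j$ be the set
of pairs $(y,\mu)$, where $y$ lies in the ball $\overline B_2$ of the $j$-th
chart and $\mu$ is a probability measure on the closed $\chi$-ball of radius
$r_1$ about $y$. It is compact for weak convergence of measures. Using the
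coordinates of the $j$-th chart, define on $\mathcal X_j$ the continuous
functions
\[
 x_\mu=\int x\,d\mu,\qquad V=\int\chi_y[x-x_\mu]\,d\mu,\qquad
 \zeta=x_\mu-y,\qquad \Theta=\Theta_j=\bigl(V^2+a^2|\zeta|^2\bigr)^{1/2}.
\]

\begin{lemma}\label{lem:charts}
There is $C_1$, independent of $a$, such that $\Theta_{j'}\le C_1\Theta_j$
on $\mathcal X_j\cap\mathcal X_{j'}$.
\end{lemma}
\begin{proof}
On the overlap of the two balls $\overline B_3$, the transition map agrees
with a smooth compactly supported map $T:\CC^n\to\CC^n$. The variance in the
second chart is at most $C\int|T(x)-T(x_\mu)|^2d\mu\le CV$. Taylor's formula
at $x_\mu$ gives $|\int T\,d\mu-T(y)|\le C(V+|\zeta|)$. Finally $a\le1$.
\end{proof}

Fix a smooth function $\psi_0\ge0$ on $\CC^n$ with $\psi_0=0$ on $B_1$ and
$e^{\psi_0}>C_1$ on $\partial B_2$. For a constant $N\ge1$ let
$\phi(s)=e^{NC_0}-e^{-Ns}$. On $[-C_0,0]$,
\[
 \phi\ge0,\qquad N\le\phi'\le Ne^{NC_0},\qquad \phi''=-N\phi'.
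\]
In each chart put $\psi=\phi(u)+\psi_0\ge0$.

Let $\rho\in C[0,\infty)\cap C^1(0,\infty)\cap C^2(0,a^2)$ be a concave
function with
\begin{equation}\label{eq:rho}
 \rho(0)=0,\qquad \rho'\ge a^{-2},\qquad
 -s\rho''(s)\le\rho'(s)\quad(0<s<a^2).
\end{equation}
On the disjoint union of the spaces $\mathcal X_j$ we consider
\[
 Z(y,\mu)=\int u\,d\mu-u(y)-\rho(Q),\qquad Q=e^{\psi(y)}\Theta .
\]

\begin{proposition}\label{prop:max}
There are $N$, $C_*$ and $\tau_0>0$, depending only on the data, with the
following property. If $\tau\le\tau_0$ and $\max Z>0$, then at a maximum
point $0<Q<a^2$ and
\[
 \eta:=-\frac{Q\rho''(Q)}{\rho'(Q)}\le
 C_*\bigl(K\sqrt Q+\varpi(\sqrt Q)\bigr).
\]
\end{proposition}

The proof occupies the rest of this section. Constants $C,c$, and those
implied by $O(\cdot)$, are independent of $N,\tau,K,\rho$. Constants $C_N$
may depend on $N$, but not on $\tau,K,\rho$. We choose $N$ in
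Lemma~\ref{lem:matrix} and choose $\tau_0$ afterwards. So we may assume that
$C_N\sqrt\tau\le1$ for each of the finitely many constants $C_N$ that occur.

\subsection{The first variation}
Fix a point $(y,\mu)\in\mathcal X_j$ where $Z$ attains a positive maximum.
Then $\Theta>0$, since $\Theta=0$ means $\mu=\delta_y$. Also $y\in B_2$. For
if $y\in\partial B_2$, Lemma~\ref{lem:charts} shows that the same pair has a
smaller $Q$, and so a larger $Z$, in a chart for which $y\in B_1$.

After a complex linear change of coordinates, bounded together with its
inverse by $C$, we have $\chi_y=I$. From now on $|\cdot|$,
$\langle\cdot,\cdot\rangle$ and $\Sigma$ refer to the new coordinates, so
that $\Sigma(y)=I$. The norm of $\zeta$ in the definition of $\Theta$ becomes
a fixed Euclidean norm uniformly equivalent to $|\cdot|$.

For fixed $y$, the quantities $Q$ and $Z$ depend on $\mu$ only through the
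integral of $(u(x),x,|x|^2)\in\R^{2n+2}$. By Carath\'eodory's theorem we may
therefore assume that
\[
 \mu=\sum_l\mu_l\delta_{x_l},\qquad \mu_l>0,
\]
with at most $2n+3$ atoms. Regard $\Theta$ as a function of $(V,\zeta)$, and
write its differential at the maximum point as
$\theta\,dV+a\,\nu\cdot d\zeta$. Then
\begin{equation}\label{eq:nu}
 \theta=\frac V\Theta,\qquad
 c\,\frac{a|\zeta|}\Theta\le|\nu|\le C\,\frac{a|\zeta|}\Theta,\qquad
 1-\theta^2\le C|\nu|^2 .
\end{equation}
Put
\[
 \Lambda=\rho'(Q)e^{\psi(y)}\ge a^{-2},\qquad z=x-x_\mu,\qquad
 h(x)=u(x)-\Lambda\theta|z|^2-\Lambda a\,\nu\cdot z .
\]

\begin{lemma}\label{lem:first}
At the maximum point:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\Lambda\Theta\le CK\sqrt V$ and $0<\sqrt V\le\sqrt Q\le C\tau a$;
\item $|\nu|\le C\tau$, $1-C\tau\le\theta\le1$ and $|\zeta|\le CKV$;
\item at every atom, $|z|\le C\tau a$, $Dh=0$ and
$-C\Lambda I\le D^2u\le2\Lambda\theta I$.
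\end{enumerate}
\end{lemma}
\begin{proof}
Since $\rho$ is concave and $Z>0$,
\[
 a^{-2}Q\le Q\rho'(Q)=\Lambda\Theta\le\rho(Q)\le CK(\sqrt V+|\zeta|).
\]
The term $K|\zeta|\le C\tau a^{-2}\Theta\le C\tau\Lambda\Theta$ can be
absorbed. As $V\le Q$ and $Ka^2=\tau a$, this gives (1). It also gives
$|\zeta|\le C\Theta/a\le C\tau^2a$.

Let $\mathcal B$ be the closed $\chi$-ball of radius $r_1$ about $y$, and let
$x\in\mathcal B$. Along $(1-s)\mu+s\delta_x$, the derivatives of $V$ and
$\zeta$ at $s=0$ are $|z|^2-V$ and $z$. The derivative of $Z$ is thus
$h(x)-\int h\,d\mu$, and it is nonpositive. Hence every atom maximizes $h$ on
$\mathcal B$.

Some atom has $|z|\le\sqrt V$, and so is interior to $\mathcal B$. There
$Dh=0$, which gives $\Lambda a|\nu|\le CK+2\Lambda\sqrt V$. Thus
$|\nu|\le C\tau$, and the rest of (2) follows from \eqref{eq:nu}.

At any atom, $h(x)\ge h(x_\mu)$ gives
$\Lambda\theta|z|^2\le(CK+\Lambda a|\nu|)|z|$, so $|z|\le C\tau a$. All
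atoms are therefore interior maxima of $h$. This gives $Dh=0$ and the upper
bound for $D^2u$. The lower bound follows from the upper bound and
$\Delta_\chi u\ge-C$.
\end{proof}

In particular $Q<a^2$ and $\theta\ge\frac12$. We shall often use the
consequences
\begin{equation}\label{eq:small}
 K\sqrt V\le K\max_{\supp\mu}|z|\le C\tau^2,\qquad
 |\zeta|\le\sqrt V,\qquad a|\zeta|\le C\tau V .
\end{equation}

\subsection{The second variation}
A \emph{variation} consists of a vector $w\in\CC^n$ and two functions on the
atoms, $v$ with values in $\CC^n$ and $g$ with real values, such that
$\int g\,d\mu=0$. It defines the curve
\[
 y_s=y+sw,\qquad
 \mu_s=\sum_l\mu_l\bigl(1+sg(x_l)\bigr)\delta_{x_l+sv(x_l)},
\]
which lies in $\mathcal X_j$ for small $|s|$. Dots denote derivatives at
$s=0$, and $\|\cdot\|$ is the norm of $L^2(\mu)$. Put
\begin{gather*}
 v_0=\int v\,d\mu,\qquad v'=v-v_0,\qquad m=\int gz\,d\mu,\qquad
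 \xi=a\Bigl(\dot\zeta-\frac{\dot V}V\zeta\Bigr),\\
 X=\int\bigl(2z\cdot v'+g|z|^2\bigr)d\mu,\qquad
 J=V|w|+\int\bigl(|z||v'|+|g||z|^2\bigr)d\mu .
\end{gather*}

\begin{lemma}\label{lem:second}
For every variation,
\begin{equation}\label{eq:dots}
 \dot\zeta=v_0+m-w,\qquad \dot V=X+O(V|w|),\qquad
 \dot\Theta=\dot V/\theta+\nu\cdot\xi,
\end{equation}
and
\begin{equation}\label{eq:second}
\begin{aligned}
 \frac1\Lambda\Bigl(\int D^2u[v]\,d\mu-D^2u(y)[w]\Bigr)
 \le{}&2\theta\bigl(\|v'\|^2-2v_0\cdot m-|m|^2\bigr)\\
 &+2\dot\psi\dot\Theta+\Theta\dot\psi^2+\Theta D^2\psi[w]\\
 &-\frac\eta\Theta(\dot\Theta+\Theta\dot\psi)^2
   +C|w|J+C\frac{|\xi|^2}V .
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
The barycenter of $\mu_s$ has derivative $v_0+m$. The covariance matrix of
$\mu_s$ has derivative $\int(zv'^*+v'z^*+g\,zz^*)\,d\mu$, and $V_s$ is the
contraction of this covariance matrix with $\chi_{y_s}$. Let $V_s^0$ be its
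contraction with $\chi_y=I$. The product rule gives
\[
 \dot V=X+O(V|w|),\qquad \ddot V=\ddot V^0+O(|w|J).
\]
Now $\Theta$ is a Euclidean norm of $(V,a\zeta)$, and
$(\dot V,a\dot\zeta)=(\dot V/V)(V,a\zeta)+(0,\xi)$. The Hessian of this norm
annihilates the radial direction and is bounded by $C/\Theta$. This proves
\eqref{eq:dots} and
\[
 \ddot\Theta\le\theta\ddot V^0+a\,\nu\cdot\ddot\zeta+C|w|J+C|\xi|^2/V .
\]

With $h$ held fixed, we have the identity
\[
 \int u\,d\mu_s-\Lambda\theta V_s^0-\Lambda a\,\nu\cdot(x_{\mu_s}-x_\mu)
 =\int h\,d\mu_s+\Lambda\theta|x_{\mu_s}-x_\mu|^2 .
\]
Since $Dh=0$ at the atoms, its second derivative is
\[
 \int D^2h[v]\,d\mu+2\Lambda\theta|v_0+m|^2
 =\int D^2u[v]\,d\mu-2\Lambda\theta\bigl(\|v'\|^2-2v_0\cdot m-|m|^2\bigr).
\]
Finally,
\[
 \frac1\Lambda\frac{d^2}{ds^2}\Big|_{s=0}\rho(Q)
 =\ddot\Theta+2\dot\psi\dot\Theta+\Theta\dot\psi^2+\Theta D^2\psi[w]
  -\frac\eta\Theta(\dot\Theta+\Theta\dot\psi)^2 .
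\]
Inserting these formulas into $\ddot Z\le0$ gives \eqref{eq:second}.
\end{proof}

\subsection{Comparison of complex Hessians}
From now on $\phi'$ stands for $\phi'(u(y))$. Define a complex linear form
$\ell$, a vector $q$ and matrices $B_z$ by
\[
 \ell(w)=\langle w,q\rangle=\phi'\sum_ju_j(y)w^j,\qquad
 B_zw=\langle w,z\rangle q-\ell(w)z .
\]
Then $|q|\le C_NK$. The matrix $B_z$ is skew-Hermitian and real linear in
$z$, so $\int B_z\,d\mu=0$. Put
\[
 U=\Sigma(x)e^{B_z},\qquad
 \widehat A[w]=\int\omega_u(x)[Uw]\,d\mu,\qquad t=\Lambda\Theta\phi' .
\]
The integrand defining $\widehat A$ is a unitary conjugate of $A_u(x)$. By
concavity and Lemma~\ref{lem:first},
\begin{equation}\label{eq:Ahat}
 \widehat A\in\Gamma,\qquad F(\widehat A)\ge\int G\,d\mu,\qquad
 |\widehat A|\le C\Lambda,\qquad t\le C_NK\sqrt V .
\end{equation}
Fix $\delta>0$ with $\lambda_\chi(\omega-\delta\chi)\in\Gamma$ on $M$.

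\begin{lemma}\label{lem:matrix}
If $N$ is large and then $\tau_0$ is small, we have
\[
 P:=(1+t)\,\omega_u(y)-\widehat A-t(\omega_y-\delta I)\ge0 .
\]
\end{lemma}
\begin{proof}
Fix $w\in\CC^n$ and use the variation
\[
 v=Uw,\qquad g=\kappa|q|^2\,w\cdot z,\qquad \kappa=Ne^{NC_0}.
\]
We measure errors by the quantities
\[
 L=\sqrt V|\ell(w)|,\qquad S=|q|\,\|\langle w,z\rangle\|,\qquad
 T=S+\sqrt V|w|,\qquad R=T+\sqrt\tau L .
\]
They do not change when $w$ is replaced by $iw$. By our convention on
$\tau_0$, any term bounded by $C_N\tau(L+T)$ is at most $R$.

\smallskip
\emph{Step 1: the size of the variation.}
We have $\|B_zw+\ell(w)z\|=S$, $\|B_zw\|\le L+S$, and
$|B_z|\le C_NK|z|\le1$ at the atoms. Write $v=\Sigma(x)w+B_zw+\mathsf e$.
Then
\[
 \mathsf e=(\Sigma(x)-I)B_zw+\Sigma(x)(e^{B_z}-I-B_z)w,\qquad
 |\mathsf e|\le C_N(|\zeta|+K|z|)\,|B_zw| .
\]
By \eqref{eq:small}, $\|\mathsf e\|\le R$ and
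$\int|\mathsf e|\,d\mu\le C_NK\sqrt V(L+S)$. Taylor's formula at $x_\mu$
gives $\|\Sigma-\Sigma(x_\mu)\|\le C\sqrt V$ and
$|\int\Sigma\,d\mu-I|\le C(V+|\zeta|)\le CKV$. Therefore
\begin{equation}\label{eq:vsize}
 \|v'+\ell(w)z\|\le CR,\qquad |v_0-w|\le C_NK\sqrt V(L+T).
\end{equation}
By the Cauchy--Schwarz inequality,
$|m|\le\int|g||z|\,d\mu\le C_NK\sqrt VS$. Together with \eqref{eq:small} and
\eqref{eq:vsize}, this gives
\[
 \int|g||z|^2d\mu\le\sqrt VR,\qquad |(v_0-w)\cdot m|\le R^2,\qquad
 J\le C\sqrt V(L+R).
\]
Now \eqref{eq:dots} yields $\dot V=-2V\re\ell(w)+O(\sqrt VR)$. Since
$aK=\tau$,
\[
 |\xi|\le a|v_0-w|+a|m|+C\tau|\dot V|\le C_N\tau\sqrt V(L+T)\le\sqrt VR .
\]
Using $\theta=1+O(\tau)$, we obtain
\[
 \dot\Theta=-2V\re\ell(w)+O(\sqrt VR),\qquad
 \dot\psi=2\re\ell(w)+O(|w|).
\]

\smallskip
\emph{Step 2: cancellation.}
By Step 1,
\begin{gather*}
 2\theta\|v'\|^2\le2L^2+C(LR+R^2),\\
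 2\dot\psi\dot\Theta+\Theta\dot\psi^2=-4V(\re\ell(w))^2+O(LR+R^2).
\end{gather*}
Also $w\cdot m=\kappa|q|^2\|w\cdot z\|^2$. Discarding two nonpositive terms,
we find that the right side of \eqref{eq:second} is at most
\[
 2L^2-4V(\re\ell(w))^2-4\theta\kappa|q|^2\|w\cdot z\|^2
 +\Theta D^2\psi[w]+C(LR+R^2).
\]
Add the inequalities for $w$ and $iw$. The first two terms contribute
$4L^2-4V|\ell(w)|^2=0$. Since $U$ is complex linear, \eqref{eq:levi} gives
\begin{equation}\label{eq:summed}
 \frac1\Lambda\Bigl(\int\ddc u[Uw]\,d\mu-\ddc u(y)[w]\Bigr)
 \le-\frac\kappa2S^2+\Theta\,\ddc\psi[w]+C(LR+R^2).
\end{equation}

\smallskip
\emph{Step 3: absorption.}
Let $\epsilon=N/\phi'\in[e^{-NC_0},1]$. Since $\phi''=-N\phi'$ and
$\Theta\ge V$,
\[
 \Theta\,\ddc\psi[w]\le\Theta\phi'\,\ddc u(y)[w]-\epsilon L^2+C\Theta|w|^2 .
\]
For $\tau$ small in terms of $N$,
\[
 C(LR+R^2)\le C(LT+T^2+\sqrt\tau L^2)
 \le\epsilon L^2+C\epsilon^{-1}(S^2+V|w|^2).
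\]
The last constant $C$ does not depend on $N$. If $N\ge2C$, then
$C\epsilon^{-1}\le\kappa/2$. As $\Lambda\Theta/\epsilon=t/N$, inequality
\eqref{eq:summed} becomes
\[
 \int\ddc u[Uw]\,d\mu\le(1+t)\,\ddc u(y)[w]+\frac CN\,t|w|^2 .
\]

It remains to add $\omega$. On the convex hull of the atoms, the function
$x\mapsto\omega_x[\Sigma(x)e^{B_z}w]$ has second derivatives bounded by
$C_NK^2|w|^2$. Its value at $x_\mu$ is $\omega_y[w]+O(|\zeta||w|^2)$. Hence
\[
 \int\omega_x[Uw]\,d\mu\le\omega_y[w]+C_NK^2V|w|^2
 \le\omega_y[w]+C_N\tau^2t|w|^2,
\]
because $K^2V=\tau^2a^{-2}V\le\tau^2t$. We conclude that
$P\ge(\delta-C/N-C_N\tau^2)\,tI$. Choose $N$ with $C/N\le\delta/2$, and then
$\tau_0$.
\end{proof}

\subsection{The gain from the concavity of $\rho$}

\begin{lemma}\label{lem:gain}
Put $E=K\sqrt V$. Then $\eta\le C\Lambda^{-1}\tr P+C_NE$.
\end{lemma}
\begin{proof}
Consider the real quadratic form $W=(1+t)D^2u(y)-\int D^2u\,d\mu$. We have
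$\int|U-I|\,d\mu\le C_NE$, $t\le C_NE$, and $|D^2u|\le C\Lambda$ at the
atoms. So \eqref{eq:levi} gives
\begin{equation}\label{eq:PW}
 \tr_\R W\le4\tr P+C_N\Lambda E .
\end{equation}

Call a variation \emph{balanced} if $\dot\zeta=(X/V)\zeta$. For such a
variation, \eqref{eq:dots} gives $|\xi|\le CV|w|$ and
$\dot\Theta=X/\theta+O(V|w|)$. We also have $|X|\le2J$,
$|\dot\psi|\le C_NK|w|$, $0\le\eta\le1$, and
$\Lambda\Theta D^2\psi[w]\le tD^2u(y)[w]+C\Lambda V|w|^2$. Thus
\eqref{eq:second} implies
\begin{equation}\label{eq:balanced}
\begin{aligned}
 \frac1\Lambda\Bigl(\int D^2u[v]\,d\mu-(1+t)D^2u(y)[w]\Bigr)
 \le{}&2\theta\bigl(\|v'\|^2-2v_0\cdot m-|m|^2\bigr)-\frac{\eta X^2}{2V}\\
 &+C_N\bigl(K|w|J+E^2|w|^2\bigr).
\end{aligned}
\end{equation}
We apply this to three balanced variations.

\smallskip
\emph{Translation.} Take $v=w$ and $g=0$. Then $X=0$ and $J=V|w|$, so
\begin{equation}\label{eq:Wlower}
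 W\ge-C_N\Lambda E\,I .
\end{equation}

\emph{Dilation.} Take $w=0$, $g=0$ and $v=z+2\zeta$. Then $X=2V$, and
\[
 \int D^2u[z+2\zeta]\,d\mu\le2\Lambda\theta V-2\Lambda\eta V .
\]
At the atoms let $H=2\Lambda\theta I-D^2u\ge0$. Since $|\zeta|\le CE\sqrt V$,
we get $\int H[z]\,d\mu\ge\Lambda V(2\eta-CE)$. This integral is a sum of at
most $2n+3$ nonnegative terms. Let $x_l$ give the largest term, and put
$z_l=x_l-x_\mu$. As $\int H\,d\mu\ge\mu_lH(x_l)$, we obtain
\begin{equation}\label{eq:atom}
 \int D^2u(x)[z_l]\,d\mu(x)\le2\Lambda\theta|z_l|^2-\Lambda V(c\eta-CE).
\end{equation}

\emph{Change of weights.} Take $v=0$ and
$g=\mu_l^{-1}\mathbf 1_{\{x_l\}}-1$. Then $m=z_l$ and $X=|z_l|^2-V$. The
variation is balanced if $w=z_l-(X/V)\zeta$. Put $r=(|z_l|^2+V)^{1/2}$, so
that $Kr\le C\tau^2$. Then
\[
 |w-z_l|\le CKr^2,\qquad |w|\le2r,\qquad J\le Cr^2,
\]
and \eqref{eq:balanced} gives
\[
 (1+t)D^2u(y)[w]\ge
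 \Lambda\Bigl(2\theta|z_l|^2+\frac{\eta X^2}{2V}-C_NKr^3\Bigr).
\]
Replacing $z_l$ by $w$ on the left of \eqref{eq:atom} costs at most
$C\Lambda Kr^3$. Subtracting, we obtain
\[
 W[w]\ge\Lambda\Bigl(c\eta\,\frac{V^2+X^2}V-C_NKr^3\Bigr)
 \ge\Lambda(c\eta-C_NE)\frac{r^4}V .
\]
In the last step we used $r^4=(X+2V)^2\le5(X^2+V^2)$ and $r\ge\sqrt V$.

If $c\eta\le C_NE$ here, the lemma holds because $P\ge0$. Otherwise
$w\ne0$. Since $r^4/V\ge|w|^2/4$, the form $W$ then has an eigenvalue at
least $\Lambda(c\eta-C_NE)/4$. The other eigenvalues are bounded below by
\eqref{eq:Wlower}, and \eqref{eq:PW} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:max}]
By homogeneity, Lemmas~\ref{lem:growth} and \ref{lem:matrix}, and
\eqref{eq:Ahat},
\[
 G(y)+\log(1+t)=F\bigl(\widehat A+t(\omega_y-\delta I)+P\bigr)
 \ge\int G\,d\mu+c_0\log\Bigl(1+\frac{\tr P}{C\Lambda}\Bigr).
\]
We have $\int d_\chi(x,y)\,d\mu\le C\sqrt V$. By the concavity of $\varpi$,
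it follows that $G(y)-\int G\,d\mu\le C\varpi(\sqrt V)$. Hence
\[
 \min\{1,\Lambda^{-1}\tr P\}\le C_N\bigl(K\sqrt V+\varpi(\sqrt V)\bigr).
\]
Combine this with Lemma~\ref{lem:gain}, $\eta\le1$ and $V\le Q$.
\end{proof}

\section{$C^1$ and $C^{1,\beta}$ estimates}\label{sec:gradient}

Fix $N$ and $C_*$ as in Proposition~\ref{prop:max}, and fix $\tau\le\tau_0$
with $2C_*(\tau+\varpi(\tau))\le\frac14$. These numbers depend only on the
data, so constants $C$ may now depend on them. Write
$\mathcal I(r)=\int_r^1\varpi(s)\,ds/s$.

Define $\rho$ by $\rho(0)=0$, $\rho'(s)=a^{-2}$ for $s\ge a^2$, and
\[
 \rho'(s)=a^{-2}\exp\Bigl(2C_*\int_s^{a^2}
   \bigl(K\sqrt{s'}+\varpi(\sqrt{s'})\bigr)\frac{ds'}{s'}\Bigr),
 \qquad 0<s\le a^2 .
\]
On $(0,a^2)$ we have
\begin{equation}\label{eq:ode}
 -\frac{s\rho''(s)}{\rho'(s)}=2C_*\bigl(K\sqrt s+\varpi(\sqrt s)\bigr)
 \le\frac14 .
\end{equation}
Hence $s^{1/4}\rho'(s)$ is nondecreasing, $\rho(s)\le\frac43s\rho'(s)$, and
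\eqref{eq:rho} holds. The function $\mathcal M(r)=\rho'(r^2)$ is
nonincreasing, $r^{1/2}\mathcal M(r)$ is nondecreasing, and
\begin{equation}\label{eq:M}
 r^2\mathcal M(r)\le(r/a)^{3/2}\quad(r\le a),\qquad
 \mathcal M(r)\le CK^2e^{C\mathcal I(r)}\quad(r\le1).
\end{equation}

\begin{lemma}\label{lem:taylor}
There is $r_2>0$, depending only on the atlas and $\chi$, such that in each
chart
\[
 u(y+h)-u(y)-Du(y)\cdot h\le C|h|^2\mathcal M(|h|),\qquad
 y\in B_{3/2},\quad 0<|h|\le r_2 .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:ode} and Proposition~\ref{prop:max}, we have $Z\le0$. Take
$\mu=\frac12(\delta_y+\delta_{y+h})$ and the base point $y+h/2$. This pair is
allowed if $r_2$ is small. It has $\zeta=0$ and $Q\le C|h|^2$. If
$\mathcal R(h)$ denotes the left side in the lemma, then
\[
 \mathcal R(h)-2\mathcal R(h/2)=u(y+h)+u(y)-2u(y+h/2)
 \le2\rho(C|h|^2)\le C|h|^2\mathcal M(|h|).
\]
Apply this to $2^{-j}h$, multiply by $2^j$, and sum over $j\ge0$. The result
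follows, since $2^j\mathcal R(2^{-j}h)\to0$ and
$\mathcal M(2^{-j}r)\le2^{j/2}\mathcal M(r)$.
\end{proof}

\begin{proposition}\label{prop:gradient}
Every solution satisfies $K\le C$.
\end{proposition}
\begin{proof}
Suppose that solutions $u_j$, with right-hand sides $G_j$ of modulus
$\varpi$, have $K_j\to\infty$. After passing to a subsequence, $|du_j|_\chi$
attains its maximum at a point $y_j$ in the ball $B_1$ of one chart, and
$y_j\to y_\infty$. Make a linear change of coordinates so that
$\chi_{y_\infty}=I$. The functions $v_j(x)=u_j(y_j+x/K_j)$ are uniformly
bounded and uniformly Lipschitz on balls exhausting $\CC^n$. A subsequence
converges locally uniformly to a bounded Lipschitz function $v$, and
$Dv_j(0)\to p\ne0$. By Lemma~\ref{lem:taylor} and \eqref{eq:M},
\[
 v(x)\le v(0)+p\cdot x+C|x|^{3/2}
\]
near $0$. So $v$ is not constant.

Suppose that $v-\varphi$ has a local extremum at $x$. Adding a quartic to
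$\varphi$, we may assume that it is strict. Then $v_j-\varphi$ has an
extremum of the same kind at points $x_j\to x$. In the case of a maximum,
$K_j^{-2}\omega+\ddc\varphi\ge K_j^{-2}\omega_{u_j}$ at the corresponding
points, so $\ddc\varphi(x)\in\overline\Gamma$. In the case of a minimum the
inequality is reversed. Then $\ddc\varphi(x)\in\Gamma$ would give
$0<f(\lambda(\ddc\varphi(x)))\le\lim K_j^{-2}e^{C_0}=0$. By
Theorem~\ref{thm:liouville}, $v$ is constant. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:modulus}
Every solution satisfies \eqref{eq:gradmod} for $y,y'\in B_{3/2}$ in each
chart. Consequently $\|u\|_{C^{1,\beta}}\le C_\beta$ for $0<\beta<1$, and
$\|u\|_{C^2}\le C$ if $\varpi$ is Dini.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:gradient} we may assume that $r=|y-y'|$ is small.
Let $l_y$ and $l_{y'}$ be the affine Taylor polynomials of $u$ at $y$ and
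$y'$. Put $\Phi=Cr^2e^{C\mathcal I(r)}$ with $C$ large. By
Lemma~\ref{lem:taylor}, \eqref{eq:M} and $K\le C$, the two functions
\[
 l_y+\Phi-u,\qquad l_{y'}+\Phi-u
\]
are nonnegative on $B_{4r}(y)$. Each takes the value $\Phi$ in $B_{2r}(y)$,
and $\Delta_\chi$ of each is at most $C$. By the weak Harnack inequality
\cite[Theorem 9.22]{GT}, their $L^{p_0}$ means over $B_{2r}(y)$ are at most
$C\Phi$. The same then holds for their difference $l_y-l_{y'}$. This function
is affine, so its gradient is at most $C\Phi/r$. This is \eqref{eq:gradmod}.

Since $\varpi(s)\to0$ as $s\to0$, we have $\mathcal I(r)=o(\log(1/r))$, which
gives the $C^{1,\beta}$ bounds. If $\varpi$ is Dini, then $\mathcal I$ is
bounded and $Du$ is uniformly Lipschitz.
\end{proof}

\section{A $W^{2,p}$ estimate for the complex $k$-Hessian equation}
\label{sec:w2p}

In this section $f=\sigma_k^{1/k}$. Let $u$ be a solution, and put
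$Y=1+|\nabla^2u|_\chi$. In a given chart let $Y^*$ be the Hardy--Littlewood
maximal function of $Y\mathbf 1_{B_3}$. Fix $p\ge k+1$ and
$\beta=(p+1)/(p+2)$. By Proposition~\ref{prop:modulus}, there is
$H_p\ge1$ which bounds the $C^\beta$ seminorm of $Du$ on $\overline B_3$ in
every chart. For a level $\Lambda\ge4H_p$ put
\[
 r_\Lambda=(H_p/\Lambda)^{p+2}<\tfrac14,\qquad\text{so that}\qquad
 H_pr_\Lambda^\beta=\Lambda r_\Lambda=C_p\Lambda^{-p-1}.
\]
Define
\[
 w(y)=\max\Bigl\{\int\bigl(u(x)-\Lambda|x-y|^2\bigr)d\mu(x)\Bigr\},
\]
where $\mu$ runs over the probability measures on $\overline B_3$ with
barycenter $y$. Then $w\ge u$, and $w-\Lambda|x|^2$ is the concave envelope
of $u-\Lambda|x|^2$ on $\overline B_3$.

\begin{lemma}\label{lem:envelope}
On $B_2$ the function $w$ has the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $w\in C^{1,1}$, $|D^2w|\le C\Lambda$ and
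$|D(w-u)|\le\Lambda r_\Lambda$.
\item For a suitable $C$, the matrix $A'=A_w+C\Lambda r_\Lambda I$ lies in
$\Gamma$ and satisfies $F(A')\ge G-C\varpi(r_\Lambda)$ almost everywhere.
\item $Y^*\ge c\Lambda$ on $\{w>u\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $y\in B_2$ and an optimal measure $\mu$. By concavity there is a vector
$\xi$ such that $\Pi(x)=w(y)+\xi\cdot(x-y)+\Lambda|x-y|^2$ satisfies
$\Pi\ge w\ge u$ on $\overline B_3$. Since $\int(\Pi-u)\,d\mu=0$, each point
of $\supp\mu$ minimizes $\Pi-u$ on this convex set. For two such points,
$D(\Pi-u)(x)\cdot(x'-x)\ge0$, and likewise with $x$ and $x'$ exchanged.
Adding gives $2\Lambda|x-x'|^2\le H_p|x-x'|^{1+\beta}$. So $\supp\mu$ has
diameter at most $r_\Lambda$, and it lies within $r_\Lambda$ of its
barycenter $y$.

In particular these minima are interior. On $\supp\mu$ we thus have
$Du=D\Pi$ and $D^2u\le2\Lambda I$. With $\Delta_\chi u\ge-C$ this gives
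$|D^2u|\le C\Lambda$ there. Moreover $\xi=\int Du\,d\mu$, so
$|\xi-Du(y)|\le H_pr_\Lambda^\beta$.

Translating $\mu$ shows that, for small $h$,
\[
 w(y+h)\ge w(y)+\int\bigl(u(x+h)-u(x)\bigr)d\mu .
\]
So at each point of $B_2$, the function $w$ is touched from below by a smooth
function with Hessian $\int D^2u\,d\mu\ge-C\Lambda I$. Hence
$w+C\Lambda|x|^2$ is convex. As $w-\Lambda|x|^2$ is concave, (1) follows.

Where $w$ is twice differentiable, $D^2w(y)\ge\int D^2u\,d\mu$. Since
$\Sigma$ and $\omega$ are Lipschitz, this gives
$A_w(y)+C\Lambda r_\Lambda I\ge\int A_u\,d\mu$. Now (2) follows from the
concavity and monotonicity of $F$.

If $w(y)>u(y)$, then some $x\in\supp\mu$ satisfies
$u(x)-l_y(x)>\Lambda r^2$, where $l_y$ is the affine Taylor polynomial of $u$
at $y$ and $0<r=|x-y|\le r_\Lambda$. We have $\Delta_\chi(u-l_y)\ge-C$. The
local maximum principle \cite[Theorem 9.20]{GT} and Taylor's formula give
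\[
 \Lambda r^2\le\frac C{|B_{2r}|}\int_{B_{2r}(y)}|u-l_y|+Cr^2
 \le Cr^2\int_0^1\frac1{|B_{2sr}|}\int_{B_{2sr}(y)}Y\,dx\,ds
 \le Cr^2Y^*(y).
\]
This proves (3).
\end{proof}

\begin{lemma}\label{lem:goodlambda}
There is $C_2$ such that, in each chart and for all $\Lambda\ge4H_p$,
\[
 \bigl|B_1\cap\{\tr A_u\ge C_2\Lambda\}\bigr|
 \le C\varpi(r_\Lambda)\bigl|\{Y^*\ge c\Lambda\}\bigr|
   +C_p\Lambda^{-p-1}\int_MY^{k-1}\chi^n .
\]
\end{lemma}
\begin{proof}
Choose $C_2$ with $2\tr A'\le C_2\Lambda$. Since $\sigma_k(A_u)=e^{kG}$ is
bounded below, $DF(A_u)(I)\le CY^{k-1}$. We claim that, almost everywhere in
$B_2$,
\[
 c\,\mathbf 1_{\{\tr A_u\ge C_2\Lambda\}}
 \le DF(A_u)(A_w-A_u)+C\varpi(r_\Lambda)\mathbf 1_{\{w>u\}}
   +C\Lambda r_\Lambda Y^{k-1}.
\]
On $\{w>u\}$ this follows from Lemma~\ref{lem:strict} and
Lemma~\ref{lem:envelope}(2). Almost everywhere on $\{w=u\}$ we have
$A_w=A_u$, so the left side and the first term on the right both vanish.

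Let $\vartheta\in C_c^\infty(B_2)$ be nonnegative and equal to $1$ on $B_1$.
Integrate the inequality against $\vartheta\,\omega_u^k\wedge\chi^{n-k}$,
noting that $\omega_u^k\wedge\chi^{n-k}$ is uniformly comparable to $\chi^n$.
The first term on the right becomes
\[
 \int\vartheta\,\ddc(w-u)\wedge\omega_u^{k-1}\wedge\chi^{n-k}.
\]
Integrate by parts once. Since $d\omega_u=d\omega$, no third derivative of
$u$ appears, and the result is at most
$C\sup_{B_2}|D(w-u)|\int_MY^{k-1}\chi^n$. Parts (1) and (3) of
Lemma~\ref{lem:envelope} finish the proof.
\end{proof}

\begin{proposition}\label{prop:w2p}
Every solution satisfies $\|u\|_{W^{2,p}(M)}\le C_p$ for all $p<\infty$.
\end{proposition}
\begin{proof}
It is enough to treat $p\ge k+1$. Multiply the inequality of
Lemma~\ref{lem:goodlambda} by $\Lambda^{p-1}$, integrate over
$\Lambda\ge\Lambda_0\ge4H_p$, and sum over the charts. By the maximal
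theorem,
\[
 \int_M(\tr A_u)^p\chi^n\le C_p\Lambda_0^p
 +C_p\varpi(r_{\Lambda_0})\int_MY^p\chi^n+C_p\int_MY^{k-1}\chi^n,
\]
with $C_p$ independent of $\Lambda_0$. The Calder\'on--Zygmund estimate for
$\Delta_\chi$ gives
$\int_MY^p\chi^n\le C_p+C_p\int_M(\tr A_u)^p\chi^n$. Choose $\Lambda_0$ so
large that the term containing $\varpi(r_{\Lambda_0})$ is absorbed. The last
term is absorbed by Young's inequality.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:cont}}
\label{sec:proof}

Once the Hessian is bounded, its continuity follows from the perturbation
method of Caffarelli; see Kovats \cite{Kov} for the Dini case. The reduction
to a real equation is due to Y.~Wang \cite{YW} and
Tosatti--Wang--Weinkove--Yang \cite{TWWY}, and the sharp H\"older exponent
was obtained by Chu \cite{Chu}. We give the argument in the form we need.

\begin{lemma}\label{lem:ek}
If $\varpi$ is Dini, the Hessians of all solutions have a common modulus of
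continuity. If $\varpi(r)=Br^\alpha$ with $0<\alpha<1$, the solutions are
bounded in $C^{2,\alpha}(M)$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:modulus}, and because $f=0$ on $\partial\Gamma$, the
matrices $A_u$ lie in a fixed compact convex set $\mathcal K\subset\Gamma$.
The function
\[
 \widetilde F(A)=\min_{A'\in\mathcal K}\bigl(F(A')+DF(A')(A-A')\bigr)
\]
is concave, uniformly elliptic, and equal to $F$ on $\mathcal K$. Fix
$y\in B_{3/2}$. Freezing $\chi$, $\omega$ and $G$ at $y$ in the expression
$\widetilde F(A_v)-G$ gives an operator $F_y(D^2v)$. It is concave and, by
\eqref{eq:levi}, uniformly elliptic on real symmetric matrices. The Hessian
bound gives
\[
 |F_y(D^2u)|\le C\varpi_1(r)\quad\text{on }B_r(y),\qquad
 \varpi_1(r)=\varpi(r)+r,\quad r\le1 .
\]

Let $\Phi(r)$ be the minimum of $r^{-2}\sup_{B_r(y)}|u-q|$ over quadratic
polynomials $q$ with $F_y(D^2q)=0$. The Taylor polynomial of $u$ shows that
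$\Phi\le C$. Solve $F_y(D^2v)=0$ in $B_r(y)$ with $v=u$ on the boundary. By
comparison, $|u-v|\le Cr^2\varpi_1(r)$. Apply the Evans--Krylov estimate
\cite[Theorem 6.6]{CaC} to $v-q$, with $q$ a minimizer, and use the Taylor
polynomial of $v$ at $y$ as a competitor. For some $\gamma>0$ we get
\[
 \Phi(\theta r)\le C\theta^\gamma\Phi(r)+C\theta^{-2}\varpi_1(r),
 \qquad 0<\theta\le\tfrac12 .
\]
Fix $\theta$ with $C\theta^\gamma\le\frac12$. Then
$\Phi(\theta^j)\le\epsilon_j:=C\sum_{l=0}^j2^{l-j}\varpi_1(\theta^l)$, and
$\sum\epsilon_j<\infty$ by the Dini condition. The Hessians of minimizers at
the radii $\theta^j$ and $\theta^{j+1}$ differ by at most $C\epsilon_j$, and
they converge to $D^2u(y)$. Comparing the minimizers for two centers on a
common ball, we obtain
\[
 |D^2u(y)-D^2u(y')|\le C\sum_{l\ge j}\epsilon_l
 \qquad\text{if }|y-y'|\le\theta^j/2 .
\]
This proves the first assertion.

If $\varpi(r)=Br^\alpha$, this is a $C^{2,\alpha'}$ bound for some
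$\alpha'>0$. Let $q$ be the quadratic Taylor polynomial of $u$ at $y$, and
let $L_y$ be the linearized operator with its coefficients frozen at $y$.
Since $F$ is smooth on $\mathcal K$,
\[
 |L_y(u-q)(x)|\le C|x-y|^{\alpha''},\qquad \alpha''=\min\{\alpha,2\alpha'\}.
\]
Repeat the iteration for $L_y$, where one can take $\gamma=1$, and fix
$\theta$ with $C\theta\le\frac12\theta^{\alpha''}$. This gives a
$C^{2,\alpha''}$ bound. After finitely many steps we reach the exponent
$\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $G$ be smooth. We use the continuity method for
\[
 F(A_{u_s})=sG+(1-s)F(A_0)+b_s,\qquad 0\le s\le1,
\]
starting from $(u_0,b_0)=(0,0)$. The linearization maps
$(C^{2,\alpha}(M)/\R)\times\R$ to $C^\alpha(M)$. It has index zero, and it is
injective by the strong maximum principle. This gives openness. Closedness
follows from Lemmas~\ref{lem:c0} and \ref{lem:ek} and the Schauder estimates.
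So there is a smooth solution.

In general we may subtract a constant so that $G$ vanishes somewhere. A
partition of unity and mollification give smooth functions $G_j$ converging
uniformly to $G$, with the common modulus $C(\varpi(r)+r)$. Let $(u_j,b_j)$
be the corresponding solutions. By Lemma~\ref{lem:c0},
Proposition~\ref{prop:modulus} and Lemma~\ref{lem:ek}, a subsequence
converges in $C^2(M)\times\R$. The limit solves \eqref{eq:main} and satisfies
the stated bounds. If $G\in C^\alpha$, the $G_j$ are bounded in $C^\alpha$,
and the $C^{2,\alpha}$ bound passes to the limit.

If $(u,b)$ and $(u',b')$ are two solutions, then $u-u'$ solves a linear
elliptic equation with continuous coefficients, no lower order terms, and
right-hand side $b-b'$. Evaluating at a maximum and a minimum gives $b=b'$.
The strong maximum principle and the normalization give $u=u'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
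The estimates are Lemma~\ref{lem:c0} and Propositions~\ref{prop:gradient},
\ref{prop:modulus} and \ref{prop:w2p}. Given $G\in C(M)$ and
$f=\sigma_k^{1/k}$, take $G_j$ and $(u_j,b_j)$ as in the previous proof. A
subsequence converges in $C^1(M)\times\R$ to a pair $(u,b)$ with
$u\in W^{2,p}$ for all finite $p$.

At almost every point $x_0$, the function $u$ has a quadratic Taylor
polynomial $q$ whose Hessian is the weak Hessian. For $\epsilon>0$, the
functions $q\pm\epsilon|x-x_0|^2$ touch $u$ strictly from above and below at
$x_0$. Up to constants, they touch $u_j$ at points tending to $x_0$. Let
$j\to\infty$ and then $\epsilon\to0$. The upper function gives
$A_u(x_0)\in\overline\Gamma$ and $f(\lambda(A_u(x_0)))\ge e^{G(x_0)+b}$, so
$A_u(x_0)\in\Gamma$. The lower function then gives the reverse inequality.
\end{proof}

\section{Proof of Proposition \ref{prop:sharp}}\label{sec:examples}

Let $\vartheta$ be a smooth function on $[0,\infty)$ which equals $1$ on
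$[0,\frac12]$ and vanishes on $[1,\infty)$.

\begin{proof}[Proof of \textup{(1)}]
We use the classical example for the Poisson equation. Write
$z_1=re^{i\varphi}$ and $g=\delta\,\vartheta(r)\varpi(r)\cos2\varphi$. This
function has mean zero, and it has modulus $C\delta\varpi$ because $\varpi$
is concave. The same is true of its mollifications $g_\epsilon$. Solve
$(u_\epsilon)_{1\bar1}=g_\epsilon$ with $u_\epsilon$ depending only on $z_1$
and $\sup u_\epsilon=0$. For small $\delta$, this is a solution of
\eqref{eq:main} with $b=0$ and $G=\log f(1+g_\epsilon,1,\dots,1)$, and this
$G$ has modulus $\varpi$.

A uniform $C^2$ bound would give $u\in C^{1,1}$ with $u_{1\bar1}=g$. Write
the Fourier coefficient of $\cos2\varphi$ in $u$ as $r^2c(r)$. Then $c$ and
$rc'$ are bounded, and $(r^5c')'=4\delta r^3\varpi(r)$ for $r<\frac12$. By
concavity, $c'(r)\ge\frac45\delta\,\varpi(r)/r$. Since $\varpi$ is not Dini,
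$c$ is unbounded, a contradiction.
\end{proof}

\begin{proof}[Proof of \textup{(2)}]
The equation reads $\tr A_u^{-1}=e^{-G}$. Put $\gamma=1-\alpha/2$, fix an
integer $m\ge1/(1-\alpha)$, and let
\[
 R=\bigl(|z_1|^2+|z_2|^{2m}+\epsilon^2\bigr)^{1/2},\qquad
 v=\delta R^{2\gamma},\qquad u_\epsilon=\vartheta(|z|)\,v,\qquad
 0\le\epsilon\le1 .
\]
The function $v$ is plurisubharmonic, since $\log R$ is. So
$\omega_{u_\epsilon}\ge\chi/2$ for a fixed small $\delta$. Define
$G_\epsilon$ by the equation. The normalization of $u_\epsilon$ is achieved
by subtracting a constant. Outside $B_{1/4}$, the functions $G_\epsilon$ are
smooth in $(z,\epsilon)$.

Write $d=\det(v_{j\bar l})\ge0$ and
\[
 p=v_{1\bar1}=\delta\gamma R^{2\gamma-4}\bigl(R^2-(1-\gamma)|z_1|^2\bigr)
 \ge\delta\gamma^2R^{-\alpha}.
\]
In particular $\tr_\chi\omega_{u_\epsilon}(0)\to\infty$ as $\epsilon\to0$. On
$B_{1/2}$,
\[
 e^{-G_\epsilon}=\frac{1+2/p+v_{2\bar2}/p}{1+1/p+v_{2\bar2}/p+d/p}.
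\]
The functions $1/p$, $v_{2\bar2}/p$ and $d/p$ are nonnegative, and smooth in
$(z,\epsilon)\ne0$. Under the dilations
$(z_1,z_2,\epsilon)\mapsto(sz_1,s^{1/m}z_2,s\epsilon)$ they are homogeneous
of degrees $\alpha$, $2-2/m$ and $2-2/m-\alpha$. All three degrees are at
least $\alpha$. On bounded sets, each of these functions is therefore
$O(R^\alpha)$, with gradient $O(R^{\alpha-1})$. Since $R$ is locally
Lipschitz, each is locally $C^\alpha$ in $(z,\epsilon)$: use the gradient
bound for two points at distance less than $cR$, and the size bound
otherwise. So the $G_\epsilon$ are bounded in $C^\alpha(M)$ and converge
uniformly to $G_0$.

Since $f(\lambda)<\min(\lambda_1,\lambda_2)$, we have
$\omega_{u_0}>e^{G_0}\chi$ away from the origin. For small $s>0$, the same
inequality holds for $u'=u_0+s\,\vartheta(|z|)\log|z|$. On $B_{1/2}$ it also
holds for $u''=(\sup e^{G_0})|z|^2-C'$. Choose $C'$ so that $u''<u'-2$ near
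$\partial B_{1/2}$. Let $\underline u$ be a regularized maximum of $u'$ and
$u''$ on $B_{1/2}$, extended by $u'$. It equals $u''$ near the origin, so it
is smooth. Its complex Hessian dominates a convex combination of those of
$u'$ and $u''$. Hence $\omega_{\underline u}>e^{G_0}\chi$ on $M$.
Compactness and the uniform convergence of $G_\epsilon$ finish the proof.
\end{proof}

\end{document}
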